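\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Os}{\Omega^{\mathrm{spin}}}
\newcommand{\Kthree}{\mathrm{K3}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}

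\title{Positive scalar curvature with circle singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Schoen's conjecture on the scalar curvature of $L^\infty$-metrics fails in every dimension $n\ge5$. The earlier counterexamples begin in dimension eight. The product of a K3 surface with the torus $\T^{n-4}$ is not homotopy equivalent to any manifold of positive scalar curvature (``psc''), yet it carries an $L^\infty$-metric which is smooth and uniformly psc away from one copy of the torus. For $n=5$ the singular set is a circle. The metrics are self-similar, and they come from a general bordism criterion. For $5\le n\le7$ we show that the codimension of our examples cannot be raised, and that point singularities never give spin counterexamples. Dimension four remains open. There we prove that an oriented manifold with such a singular metric becomes psc after connected sum with copies of $S^2\times S^2$, and that its Seiberg--Witten invariants vanish if $b^+\ge2$.
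\end{abstract}

\maketitle

\section{Introduction}

A basic question about scalar curvature is how much regularity a metric needs before the topological obstructions to positive scalar curvature (``psc'') apply to it. We study this question for metrics which are smooth outside a thin set and merely bounded near it.

\begin{definition}
An \emph{$L^\infty$-metric} on a closed manifold $M$ is a measurable symmetric $2$-tensor $g$ with $\Lambda^{-1}g_0\le g\le\Lambda g_0$ almost everywhere, for a smooth metric $g_0$ and a constant $\Lambda$. Let $S\subset M$ be a closed submanifold, whose components may have different dimensions. We call $g$ a \emph{singular psc metric on $(M,S)$} if it is smooth and satisfies $\scal_g>0$ on $M\setminus S$.
\end{definition}

The following conjecture was recorded by Li--Mantoulidis.

\begin{conjecture}[{Schoen, see \cite[Conjecture 1.5]{LM}}]\label{conj}
Suppose that the closed manifold $M$ has no smooth psc metric and that $S\subset M$ has codimension at least three. Then every $L^\infty$-metric which is smooth with $\scal\ge0$ on $M\setminus S$ extends to a smooth Ricci-flat metric on $M$.
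\end{conjecture}

The extension must be understood up to a change of smooth structure \cite{CFZ}. We are concerned with the \emph{obstruction aspect} of the conjecture, which is free of this ambiguity: there should be no singular psc metric on $(M,S)$.

This holds in dimension three \cite{LM}, and for enlargeable $4$-manifolds by Kazaras \cite{Kaz}. More recent positive results concern tori (Wang--Wang--Xie \cite{WWX}), enlargeable spaces (Bi--Zhu \cite{BZ}), the positive mass theorem (Khuri--Wang--Wang \cite{KWW}), and metrics which are continuous or uniformly close to a smooth one (see Antonelli--Sz\'ekelyhidi \cite{AS}). On the other hand, Cecchini--Frenck--Zeidler \cite{CFZ} constructed counterexamples in all dimensions $n\ge8$, with singular sets of codimension at least eight. To our knowledge, the obstruction aspect has remained open for $4\le n\le7$. Our main result settles three of these four dimensions.

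\begin{theoremx}\label{thm:main}
Let $n\ge5$, $M=\Kthree\times\T^{n-4}$ and $S=\{\ast\}\times\T^{n-4}$. No closed smooth manifold homotopy equivalent to $M$ admits a psc metric, but there is a singular psc metric on $(M,S)$. Its scalar curvature is uniformly positive, and it has regularity $W^{2,p/2}$ for every $p<4$.

In particular, Conjecture~\ref{conj} is false in every dimension $n\ge5$.
\end{theoremx}

The construction in \cite{CFZ} removes a ball from a simply connected spin manifold with non-zero index, puts a psc metric with product boundary on the rest, and cones off the boundary. Further examples arise as products with tori. This method cannot reach below dimension eight. The index vanishes on simply connected manifolds of dimension $5$, $6$ and $7$, and the K3 surface has no singular psc metric at all (Theorem~\ref{thm:four} below). Our metrics depend on the torus variable in an essential way. Near $S$ they are self-similar under a covering map which expands the normal directions and the torus at the same rate.

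Theorem~\ref{thm:main} is a special case of the following criterion. We write $r$ for the distance to $S$ and $\nabla$ for the Levi-Civita connection, both with respect to a smooth background metric.

\begin{theoremx}\label{thm:criterion}
Let $M$ be a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\pi$. Let $S=T_1\sqcup\dots\sqcup T_l\subset M$ be a union of embedded tori of codimension at least four with trivialized normal bundles; points are allowed. Suppose that there are closed spin manifolds $X_i$ of dimension $n-\dim T_i$ such that
\[
[M]-\sum_i[X_i\times T_i]\in\Os_n(B\pi)
\]
is represented by a possibly empty psc manifold. Here $T_i$ has the induced spin structure, and $X_i\times T_i$ maps to $B\pi$ through $T_i\subset M$. Then there is a singular psc metric $g$ on $(M,S)$ with
\[
\scal_g\ge c\,r^{-2},\qquad |\nabla^jg|\le C_j\,r^{-j}\quad(j\ge0)
\]
for positive constants $c$ and $C_j$.
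\end{theoremx}

\begin{corollaryx}\label{cor}
Let $M$ be a closed connected spin manifold of dimension $n\ge5$. There is a singular psc metric on $(M,S)$ in each of the following cases.
\begin{enumerate}
\item $\pi_1(M)$ is free, and $S$ consists of a point and of circles representing a basis.
\item $n=5$, $\pi_1(M)$ has a $2$-dimensional classifying space, and $S$ is one suitably chosen circle.
\end{enumerate}
\end{corollaryx}

Our next result shows that the singular sets in Theorem~\ref{thm:main} have the smallest possible dimension when $n\le7$. Let $\alpha(M;\pi)\in\KO_n(C^*\pi)$ denote the Rosenberg index of a spin manifold, where $C^*\pi$ is the maximal real group $C^*$-algebra. It is non-zero for $\Kthree\times\T^{n-4}$.

\begin{theoremx}\label{thm:sharp}
Let $M$ be a closed connected spin manifold of dimension $5\le n\le7$ with fundamental group $\pi$. Suppose that there is a singular psc metric on $(M,S)$.
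\begin{enumerate}
\item If $S$ is finite, then $M$ admits a smooth psc metric.
\item If $S$ has codimension at least five, then $\alpha(M;\pi)=0$.
\end{enumerate}
\end{theoremx}

This leaves dimension four, which we have not been able to decide. We prove a stable form of the obstruction aspect for all oriented $4$-manifolds, and we prove it without stabilization whenever Seiberg--Witten invariants provide the obstruction.

\begin{theoremx}\label{thm:four}
Let $M$ be a closed connected oriented $4$-manifold and let $S$ have codimension at least three. Suppose that there is a singular psc metric on $(M,S)$.
\begin{enumerate}
\item For some $k\ge0$, the manifold $M\,\#\,k(S^2\times S^2)$ admits a smooth psc metric.
\item If $b^+(M)\ge2$, then all Seiberg--Witten invariants of $M$ vanish.
\end{enumerate}
\end{theoremx}

Under the same hypotheses, Kazaras \cite[Theorem A]{Kaz} obtained a degree one map from a psc manifold to $M$. As he points out, this leaves open manifolds such as $\Kthree\,\#\,\overline{\C P^2}$. These are covered by part (2).

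\begin{remark}
The stabilization in part (1) may be hard to remove. Doing so would show that every invertible homotopy $4$-sphere admits a psc metric, see Example~\ref{ex:spheres}. That statement would follow from the smooth Schoenflies conjecture, and we know of no proof.
\end{remark}

Section~\ref{sec:counter} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:criterion} and of Corollary~\ref{cor}. It does not depend on the rest of the paper. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}, and Theorem~\ref{thm:four} in Section~\ref{sec:four}.

\section{Self-similar counterexamples}\label{sec:counter}

The plan is as follows. We find a neighborhood $D$ of the torus in $X\times\T^d$ whose complement has a psc metric. A finite cover of $X\times\T^d$ is again $X\times\T^d$, and passing to it produces a second, much thinner neighborhood $D_1\subset D$ of the same kind. A bordism argument fills the shell between the two with a psc metric. Finite covers of this one shell then exhaust the complement of the torus in $D$.

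Combining the surgery theorem with a scale invariant end is the strategy of \cite{CFZ}. Stacking finite covers of a bordism over a torus is a device from the topology of manifolds, see Siebenmann \cite{Sie}.

A metric on a compact manifold $V$ is \emph{collared} if it has the form $h+dt^2$ near $\partial V$. Since collars are unique up to isotopy, we may prescribe the collar in which this holds. We use three standard facts.
\begin{itemize}
\item Surgeries of codimension at least three preserve psc, and change the metric only near the surgery sphere \cite{GL2,SY}.
\item If an $n$-manifold with a collared psc metric is enlarged by a handle of index at most $n-3$, the metric extends to a collared psc metric \cite{Gaj}.
\item Isotopic psc metrics on $Y$ are the boundary values of a collared psc metric on $Y\times[0,1]$ \cite{GL2}.
\end{itemize}
We also use the cut-and-paste relation
\begin{equation}\label{eq:cut}
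[V_1\cup D]-[V_2\cup D]=[V_1\cup-V_2],
\end{equation}
which holds in bordism whenever $\partial V_1=\partial V_2=-\partial D$.

The first lemma is the well-known bordism theorem relative to the boundary, compare \cite{GL2,RS}. We recall its proof because we need it in the borderline dimension five.

\begin{lemma}\label{lem:bordism}
Let $V$ and $V'$ be compact spin manifolds of dimension $n\ge5$ with maps to $B\Gamma$, whose boundaries are identified compatibly with these structures. Suppose that $V$ is connected, that $\pi_1(V)\to\Gamma$ is an isomorphism, and that $[V\cup-V']=0\in\Os_n(B\Gamma)$. If $V'$ has a collared psc metric, then $V$ has one with the same boundary metric.
\end{lemma}

\begin{proof}
View a null-bordism $Q$ as a bordism from $V'$ to $V$ which is a product over $\partial V$. After surgeries in its interior, $Q$ is connected and $\pi_1(Q)\cong\Gamma$. Then $\pi_2(Q,V)$ is a finitely generated $\Z\Gamma$-module and a quotient of $\pi_2(Q)$. As $Q$ is spin and $\dim Q\ge6$, further surgeries on $2$-spheres kill it. By \cite{Wal}, $Q$ is now obtained from $V\times[0,1]$ by attaching handles of index at least three. Read backwards, these handles turn $V'$ into $V$ by interior surgeries of codimension at least three.
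\end{proof}

Let $\T^d=\R^d/\Z^d$, let $g_0$ be the flat metric on $\R^m\times\T^d$, and put $T=\{0\}\times\T^d$. For an integer $\lambda\ge2$, consider the covering map
\[
\Phi\colon\R^m\times\T^d\to\R^m\times\T^d,\qquad\Phi(x,\theta)=(\lambda x,\lambda\theta).
\]
It satisfies $\Phi^*g_0=\lambda^2g_0$.

\begin{lemma}\label{lem:selfsimilar}
Let $D\subset\R^m\times\T^d$ be a compact submanifold of codimension zero with $T\subset\inte D$ and $D_1:=\Phi^{-1}(D)\subset\inte D$. Suppose that $A=D\setminus\inte D_1$ has a collared psc metric $g_A$ whose boundary metrics are $h$ on $\partial D$ and $\lambda^{-2}\Phi^*h$ on $\partial D_1$. Then $D\setminus T$ has a smooth metric $g$, collared with boundary metric $h$, such that
\begin{equation}\label{eq:estimates}
\Lambda^{-1}g_0\le g\le\Lambda g_0,\qquad|\partial^jg|\le C_j|x|^{-j},\qquad\scal_g\ge c|x|^{-2}
\end{equation}
for positive constants $\Lambda$, $C_j$ and $c$.
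\end{lemma}

\begin{proof}
Fix a two-sided collar of $\partial D$ with coordinate $t$. Its preimage under $\Phi$ is a two-sided collar of $\partial D_1$. We may assume that $g_A=h+dt^2$ near $\partial D$ and $g_A=\lambda^{-2}\Phi^*(h+dt^2)$ near $\partial D_1$. The shells $A_i=\Phi^{-i}(A)$, $i\ge0$, cover $D\setminus T$, and consecutive shells meet along their boundaries. Define
\[
g|_{A_i}=\lambda^{-2i}(\Phi^i)^*g_A.
\]
By the choice of collars, $g$ is smooth.

The function $|x|$ is bounded above and away from zero on $A$, so it is comparable to $\lambda^{-i}$ on $A_i$. In the flat coordinates, the coefficients of $g$ on $A_i$ are those of $g_A$ composed with $\Phi^i$. Moreover, $\scal_g=\lambda^{2i}\scal_{g_A}\circ\,\Phi^i$ on $A_i$. All three estimates therefore follow from the compactness of $A$.
\end{proof}

\begin{proposition}\label{prop:model}
Let $m\ge4$ and $n=m+d\ge5$. Fix a spin structure on $\T^d$ and a closed spin $m$-manifold $X$. Then there are a compact submanifold $D\subset\R^m\times\T^d$ of codimension zero with $T\subset\inte D$, a metric $h$ on $\partial D$, and a compact spin manifold $P$ over $\T^d$ with $\partial P=-\partial D$, such that:
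\begin{enumerate}
\item $D$ is built from handles of index at most $n-3$;
\item $[P\cup D]=[X\times\T^d]\in\Os_n(\T^d)$, where $D$ maps to $\T^d$ by the projection;
\item $P$ has a collared psc metric $g_P$ with boundary metric $h$;
\item $D\setminus T$ has a collared metric with boundary metric $h$ which satisfies \eqref{eq:estimates}.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the decomposition.}
We may change $X$ within its spin bordism class. So let $X$ be connected, with a handle decomposition that has a single $0$-handle $D^m$. Spin surgeries on the circles given by the $1$-handles replace these by handles of index $m-2\ge2$. Thus we may assume that there are no $1$-handles, and that the $2$-handles $H_1,\dots,H_k$ are attached disjointly to $D^m$.

Choose a handle decomposition of $\T^d$ with a single $0$-handle $D^d$. In $Z=X\times\T^d$, put
\[
D=(D^m\times\T^d)\cup\bigcup_{i=1}^k(H_i\times D^d),\qquad P=Z\setminus\inte D,
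\]
with corners smoothed. Then $D$ is $D^m\times\T^d$ with $k$ handles of index two attached. Since $\max(2,d)\le n-3$, this gives (1). All other handles in the product decomposition of $Z$ have index at least three. Dually, $P$ is built from the empty set by handles of index at most $n-3$. Hence $P$ has a collared psc metric $g_P$, and we let $h$ be its boundary metric.

\emph{Step 2: embedding $D$ in $\R^m\times\T^d$.}
The attaching circles of the $2$-handles lie in $S^{m-1}\times D^d$, so they are null-homotopic in $\partial D^m\times\T^d$. In particular, $\pi_1(D)=\Z^d$. As $n\ge5$, they bound disjoint embedded discs in $(\R^m\setminus\inte D^m)\times\T^d$. Each circle has two framings up to homotopy, because $\pi_1(\mathrm{SO}(n-2))=\Z/2$. For exactly one of them the spin structure of $D^m\times\T^d$ extends over the resulting handle. Both the framing of the handle in $Z$ and the framing induced by the disc have this property, so they agree. Therefore the inclusion of $D^m\times\T^d$ extends to an embedding $D\subset\R^m\times\T^d$.

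Now $D$ has two spin structures and two maps to $\T^d$, one of each from $Z$ and from $\R^m\times\T^d$. They agree on $D^m\times\T^d$, and $D$ is obtained from this by attaching $2$-handles. Hence the spin structures are isomorphic and the maps are homotopic. Let $f\colon Z\to\T^d$ be homotopic to the projection of $Z$ and equal to the projection of $\R^m\times\T^d$ on $D$. With this map, (2) and (3) hold.

\emph{Step 3: the shell.}
Choose $\lambda$ odd and so large that $D_1=\Phi^{-1}(D)$ lies in the interior of $D^m\times\T^d$. Let $\hat Z\to Z$ be the pullback along $f$ of the covering $\theta\mapsto\lambda\theta$ of $\T^d$. It comes with a lift $\hat f\colon\hat Z\to\T^d$ of $f$. Over $D$ this covering is $\Phi\colon D_1\to D$, and $\hat f$ restricts to the projection of $D_1$. Thus $\hat Z=\hat P\cup D_1$, where $\hat P$ covers $P$.

Since $\lambda$ is odd, pullback under $\theta\mapsto\lambda\theta$ fixes every spin structure of $\T^d$. This has two consequences. First, the spin structure which $D_1$ inherits from $\hat Z$ is the one it inherits from $D$. Second, $(\hat Z,\hat f)$ is again $X\times\T^d$ with its projection, up to spin diffeomorphism and homotopy. Put $A=D\setminus\inte D_1$, so that $Z=(P\cup A)\cup D_1$. By \eqref{eq:cut},
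\begin{equation}\label{eq:key}
[P\cup A\cup-\hat P]=[Z,f]-[\hat Z,\hat f]=0\in\Os_n(\T^d).
\end{equation}

As a finite cover of $D$, the manifold $D_1$ is built from handles of index at most $n-3$. So $D$ is obtained from $A$ by attaching handles of index at least three. It follows that $A$ is connected and that the projection induces an isomorphism $\pi_1(A)\cong\Z^d$.

By \eqref{eq:key}, Lemma~\ref{lem:bordism} applies to $V=A$ and $V'=(-P)\sqcup\hat P$. We equip $-P$ with $g_P$, and $\hat P$ with $\lambda^{-2}$ times the lift of $g_P$. The lemma yields a collared psc metric on $A$ with boundary metrics $h$ and $\lambda^{-2}\Phi^*h$. Now (4) follows from Lemma~\ref{lem:selfsimilar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Identify disjoint tubular neighborhoods of the tori $T_i$ with $\R^{m_i}\times\T^{d_i}$. Apply Proposition~\ref{prop:model} to each $X_i$ to obtain $D^{(i)}\subset M$, $h_i$ and $P_i$. Homotope the classifying map $M\to B\pi$ so that it factors through the projection to $T_i$ on each $D^{(i)}$. Let $N$ be a psc manifold representing the class in the statement, and put
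\[
V=M\setminus\bigcup_i\inte D^{(i)},\qquad V'=N\sqcup P_1\sqcup\dots\sqcup P_l.
\]
By property (1), $V$ is connected with fundamental group $\pi$. By property (2) and \eqref{eq:cut},
\[
[V\cup-V']=[M]-[N]-\sum_i[X_i\times T_i]=0.
\]
So Lemma~\ref{lem:bordism} and property (3) give a collared psc metric on $V$ with boundary metrics $h_i$. Gluing it to the metrics from property (4), we obtain the desired metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:criterion} applies with $T_1=S$ and $X_1=\Kthree$, since the class in question is zero. We have $|\nabla g|\le Cr^{-1}$ and $|\nabla^2g|\le Cr^{-2}$, and $S$ has codimension four. Hence both derivatives lie in $L^{p/2}$ for $p<4$. They are also the weak derivatives on $M$, because the boundary terms on $\{r=\varepsilon\}$ in an integration by parts are $O(\varepsilon^2)$.

Let $M'$ be a closed smooth manifold homotopy equivalent to $M$. Then $M'$ is spin. Let $F\subset M'$ be a regular fiber of a smooth classifying map $M'\to\T^{n-4}$. The signature of $F$ is a higher signature of $M'$, and those are homotopy invariant for free abelian groups \cite{Lus}. Thus $\sign(F)=\pm16$, and $\hat A(F)=-\sign(F)/8\ne0$. This number is a higher $\hat A$-genus of $M'$ with respect to a torus, so $M'$ has no psc metric \cite{GL1,Ros}.
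\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In case (1), $B\pi$ is a wedge of circles, represented by $T_1,\dots,T_l\subset M$. Hence every class in $\Os_n(B\pi)$ has the form $[X_0\times\{\ast\}]+\sum_i[X_i\times T_i]$.

In case (2), we have $\Os_5=\Os_3=0$, and $\Os_4\cong\Z$ is generated by $\Kthree$. The Atiyah--Hirzebruch spectral sequence shows that $\Os_5(B\pi)$ is a quotient of $H_1(\pi;\Os_4)$. So $[M]=[\Kthree\times T_1]$ for some embedded circle $T_1\subset M$.

In both cases Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{Obstructions in codimension at least five}\label{sec:sharp}

The proofs of Theorems~\ref{thm:sharp} and~\ref{thm:four} begin by cutting off the singular set along a minimal hypersurface. This method is due to Li--Mantoulidis \cite{LM}, and Kazaras \cite{Kaz} carried it out in dimension four. We give a proof for the range of dimensions that we need.

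\begin{lemma}\label{lem:cut}
Let $M$ be a closed connected oriented manifold of dimension $4\le n\le7$. Suppose that every component of $S$ has codimension at least $n/2+1$, and that $g$ is a singular psc metric on $(M,S)$. Then every neighborhood $U$ of $S$ contains a compact submanifold $W$ of codimension zero such that $M_0=M\setminus\inte W$ has a collared psc metric.
\end{lemma}

\begin{proof}
Choose $r_0\le1$ such that $\{r\le r_0\}$ is a tubular neighborhood contained in $U$. Put $\sigma=\scal_g/(1+\scal_g)$. The operator $-4\frac{n-1}{n-2}\Delta_g+\sigma$ is uniformly elliptic in divergence form with bounded coefficients. Its Green's function is comparable to $\operatorname{dist}(x,y)^{2-n}$, see \cite{LSW} and \cite[Section 4]{CFZ}. Integrating in $y$ over $S$ gives a smooth positive solution $G$ on $M\setminus S$, which is comparable to $r^{2-k}$ near a component of codimension $k$. For $\varepsilon>0$, the metric $g_\varepsilon=(1+\varepsilon G)^{4/(n-2)}g$ satisfies
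\[
\scal_{g_\varepsilon}=(1+\varepsilon G)^{-\frac{n+2}{n-2}}\bigl(\scal_g+\varepsilon(\scal_g-\sigma)G\bigr)>0.
\]

We now work near one component of $S$, of codimension $k$. The level sets $\Sigma_t=\{r=t\}$ are connected. Up to constants independent of $\varepsilon$, the $g_\varepsilon$-area of hypersurfaces is the background area weighted by $w_\varepsilon(r)$, where
\[
w_\varepsilon(t)=(1+\varepsilon t^{2-k})^{2(n-1)/(n-2)}.
\]
Because $2(k-2)\ge n-2$, we have
\begin{equation}\label{eq:weight}
\inf_{0<t\le r_0}w_\varepsilon(t)\,t^{n-1}>0,\qquad\lim_{t\to0}w_\varepsilon(t)\,t^{k-1}=\infty.
\end{equation}

Let $0<\delta<\varepsilon^{1/(k-2)}<r_0/4$. Let $E$ minimize the $g_\varepsilon$-perimeter $\mathcal P$ among all sets with $\{r<\delta\}\subset E\subset\{r\le r_0/2\}$. As $n\le7$, the boundary $\partial E$ is a smooth stable minimal hypersurface in the region $\delta<r<r_0/2$. We need three estimates, whose constants do not depend on $\varepsilon$ or $\delta$.
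\begin{enumerate}
\item[(a)] Comparison with $\{r<\varepsilon^{1/(k-2)}\}$ gives $\mathcal P(E)\le C\varepsilon^{(k-1)/(k-2)}$.
\item[(b)] Suppose that $x\in\partial E\cap\Sigma_t$ with $2\delta\le t\le r_0/4$. On the background ball of radius $t/2$ around $x$, the weight varies by a bounded factor. So $E$ is a quasiminimizer of the background perimeter there, with a uniform constant. By the lower density bound for quasiminimizers \cite{DS}, the $g_\varepsilon$-area of $\partial E$ in $\{t/2<r<3t/2\}$ is at least $c\,w_\varepsilon(t)t^{n-1}$.
\item[(c)] Suppose that one of $\Sigma_s$ and $\Sigma_t$ lies inside $E$ and the other outside, where $s<t\le r_0$. Then almost every normal segment between them meets $\partial E$. Radial projection to the unit normal bundle gives $\mathcal P(E)\ge c\inf_{s\le\tau\le t}w_\varepsilon(\tau)\tau^{k-1}$.
\end{enumerate}

Fix a small $\varepsilon$. By (a) and (b), the level $\Sigma_{r_0/4}$ misses $\partial E$. By (a) and (c), applied with $s=r_0/4$ and $t=r_0$, it lies outside $E$.

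Next consider the levels $t_j=4^{-j}r_0\ge2\delta$ with $j\ge1$. The regions in (b) are disjoint for different $j$. By (a), (b) and \eqref{eq:weight}, the number of these levels which meet $\partial E$ is bounded independently of $\delta$. By (a), (c) and \eqref{eq:weight}, there is a threshold independent of $\delta$ below which no level lies outside $E$. So for small $\delta$, some $\Sigma_{t_j}$ lies in the interior of $E$.

Let $W$ be the closure of $(E\cup\{r<t_j\})\cap\{r<r_0/4\}$, and take the union over the components of $S$, using the same $\varepsilon$ for all of them. Then $Y=\partial W$ is a closed two-sided stable minimal hypersurface in $(M\setminus S,g_\varepsilon)$. By Schoen--Yau \cite{SY}, the induced metric on $Y$ is conformal to a psc metric $h$. The manifold $(M_0,g_\varepsilon)$ has positive scalar curvature and minimal boundary, so its relative Yamabe constant is positive. By Akutagawa--Botvinnik \cite[Corollary B]{AB}, these two facts imply that $h$ extends to a collared psc metric on $M_0$.
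\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Apply Lemma~\ref{lem:cut} to a tubular neighborhood $U$ of $S$.

(1) Here $U$ is a union of balls, so we may assume that the classifying map $u\colon M\to B\pi$ is constant on $W$. The double $N=M_0\cup-M_0$ has a psc metric. Map it to $B\pi$ by $u$ on the first half and by the constant map on the second. By \eqref{eq:cut}, $[N]=[M,u]-[M,\mathrm{const}]$. The last term vanishes because $\Os_n=0$ for $5\le n\le7$. Now apply Lemma~\ref{lem:bordism} with empty boundary.

(2) A compact spin $n$-manifold $V$ over $B\Gamma$ with a psc metric $h$ on its boundary has an index $\alpha(V,h;\Gamma)\in\KO_n(C^*\Gamma)$. It is natural in $\Gamma$ and vanishes if $h$ extends to a collared psc metric. If a closed manifold is cut into two such pieces, its Rosenberg index is the sum of their indices. See \cite{Bun,RS,XY}. Hence $\alpha(M;\pi)=\alpha(W,h;\pi)$. Since $W\subset U$, this is a sum of elements coming from the groups $\KO_n(C^*\Gamma_i)$, where $\Gamma_i$ is the fundamental group of a component $S_i$ of $S$.

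These groups vanish. Recall that $\KO_5=\KO_6=\KO_7=0$ and $\dim S_i\le n-5\le2$. If $\Gamma_i$ is trivial or $\Z/2$, then $C^*\Gamma_i$ is a sum of copies of $\R$. Otherwise $S_i$ is a circle or an aspherical surface. Then $\KO_n(C^*\Gamma_i)\cong\KO_n(S_i)$ by the Baum--Connes isomorphism for groups with the Haagerup property \cite{HK,Sch}. This is zero because $H_j(S_i;\KO_{n-j})=0$ for all $j$.
\end{proof}

\section{Obstructions in dimension four}\label{sec:four}

To prove Theorem~\ref{thm:four}(1), we replace $W$ by a psc manifold without changing the bordism class of $M$. Kazaras \cite[Theorem B]{Kaz} constructed oriented psc fillings of psc $3$-manifolds. We need spin fillings, and we obtain them from orbifolds.

Our orbifolds are compact, oriented and $4$-dimensional, with isolated singular points. A spin structure on an orbifold means one on its regular part. The Gromov--Lawson deformation at a point is equivariant under finite groups of isometries. Therefore, removing balls around the singular points of a psc orbifold leaves a manifold with a collared psc metric whose new boundary components are round space forms. Conversely, a round boundary component $S^3/\Gamma$ can be capped by $D^4/\Gamma$ with a torpedo metric, that is, a rotationally symmetric collared psc metric of non-negative curvature.

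\begin{lemma}\label{lem:filling}
Every round space form $Y=S^3/\Gamma$, with any orientation and spin structure, bounds a compact spin manifold with a collared psc metric.
\end{lemma}

\begin{proof}
The statement does not depend on the orientation. After conjugation in $\mathrm O(4)$ we may therefore assume that $\Gamma\subset\mathrm U(2)$ \cite[Section 4]{Sco}. Spin structures on $Y$ then correspond to square roots of the character $\det\colon\Gamma\to\mathrm U(1)$.

Suppose first that $\Gamma$ is cyclic of order $p$. We use induction on $p$, the case $p=1$ being clear. Let $\Gamma$ be generated by $\operatorname{diag}(\zeta,\zeta^q)$, where $\zeta=e^{2\pi i/p}$ and $0<q<p$. Choose $q'\in\{q,q-p\}$ such that $1+q'+p$ is even. Let $O$ be the quotient of the round $S^5\subset\C^3$ by the circle action with weights $(1,q',p)$. By O'Neill's formula, $O$ has positive curvature. It has one singular point with link $Y$, and at most one more, whose group is cyclic of order $|q'|<p$.

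The tangent bundle of the regular part is stably $L\oplus L^{q'}\oplus L^p$, where $L$ is the line bundle of weight one. The square root $L^{(1+q'+p)/2}$ of its determinant defines a spin structure. On $Y$ this is the square root of $\det$ which sends the generator to $\zeta^{(1+q'+p)/2}$. If $p$ is odd, $Y$ has only one spin structure. If $p$ is even, both values of $q'$ are admissible, and the two square roots differ by $\zeta^{p/2}=-1$. So every spin structure occurs. Remove balls around the singular points and fill the second link by induction.

Now suppose that $\Gamma$ is not cyclic. The scalar matrices induce an isometric circle action on $Y$, which we make effective. Its stabilizers are those of the image $\bar\Gamma\subset\mathrm{PU}(2)=\mathrm{SO}(3)$ acting on $S^2$. The group $\bar\Gamma$ is not cyclic, for otherwise $\Gamma$ would be abelian and hence cyclic. So $\bar\Gamma$ contains a half-turn. Consequently $-1\in S^1$ fixes some orbit pointwise and rotates its normal planes by a half-turn. Any lift of $-1$ to the spin structure has order four, so the circle action does not lift.

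The rotation action on $D^2$ does not lift either. Hence the diagonal action on $Y\times D^2$ does, and $O=(Y\times D^2)/S^1$ is a spin orbifold. Its singular points have cyclic groups. The slice $Y\times\{1\}$ identifies $\partial O$ with the spin manifold $Y$.

Give $D^2$ a torpedo metric. Then $Y\times D^2$ has non-negative curvature, and every horizontal space contains a plane tangent to $Y$. By O'Neill's formula, the quotient metric is psc, and it is collared. The same argument shows that the metrics on $(Y\times S^1)/S^1$ are psc for every length of the circle factor. They tend to the round metric as the length grows, so the boundary metric is isotopic to the round one. Finally, remove balls around the singular points and apply the cyclic case.
\end{proof}

We use two facts about the complex index of the Dirac operator on a closed spin orbifold $O$, see \cite{FF,Ue}. First, by Kawasaki's formula,
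\begin{equation}\label{eq:kawasaki}
\ind(O)=-\tfrac18\Bigl(\sign(O)+\sum_x\delta_x\Bigr).
\end{equation}
Here $\delta_x$ depends only on the oriented spin link of the singular point $x$, and changes sign with the orientation. Second, the $10/8$-theorem of Fukumoto--Furuta states that if $O$ is connected with $b_1(O)=0$, then either $\ind(O)=0$ or $1-b^-(O)\le\ind(O)\le b^+(O)-1$. In particular,
\begin{equation}\label{eq:FF}
b_2(O)=0\quad\Longrightarrow\quad\ind(O)=0.
\end{equation}
No assumption on $b_1$ is needed in \eqref{eq:FF}. Indeed, spin surgery on loops representing a basis of $H_1(O;\Q)$ changes neither $b_2$ nor the index.

\begin{proposition}\label{prop:replace}
Let $W$ be a compact spin $4$-manifold whose intersection pairing on $H_2(W;\Q)$ is zero. Let $h$ be a psc metric on $Y=\partial W$, and let $f\colon W\to S^1$ be a map. Then there is a compact spin manifold $F$ over $S^1$ with $\partial F=-Y$, carrying a collared psc metric with boundary metric $h$, such that $[W\cup F]=0\in\Os_4(S^1)$. The same holds with a point in place of $S^1$.
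\end{proposition}

\begin{proof}
By Perelman's work, each component of $Y$ is a connected sum of spherical space forms and copies of $S^1\times S^2$. So $Y$ arises from a disjoint union $Y'$ of round space forms by $0$-surgeries. Their trace $H$ has a collared psc metric. By Marques \cite{Mar}, any two psc metrics on a closed connected orientable $3$-manifold are isotopic up to diffeomorphism. We may therefore assume that the boundary metric on $Y$ is $h$.

Seen from $Y$, the bordism $H$ consists of $3$-handles. Hence the spin structure and the map $f$ extend over $H$. Let $F'$ be a filling of $Y'$ from Lemma~\ref{lem:filling}, and put $F=H\cup F'$. The map to $S^1$ is null-homotopic on $Y'$, so it extends over $F'$.

The signature is injective on $\Os_4(S^1)\cong\Os_4\oplus\Os_3\cong\Z$. It remains to show that $\sign(W\cup F)=0$. Let $O_1$ and $O_2$ be the closed spin orbifolds obtained by coning off the boundary components of $W\cup H$ and of $F'$, respectively. By \eqref{eq:kawasaki} and the additivity of the signature,
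\[
-\tfrac18\sign(W\cup F)=\ind(O_1)+\ind(O_2).
\]
The orbifold $O_2$ has a psc metric, so $\ind(O_2)=0$ by the Lichnerowicz formula. The orbifold $O_1$ is obtained from $W$ by attaching $3$-handles and cones on rational homology spheres. Thus $H_2(W;\Q)\to H_2(O_1;\Q)$ is onto, and the intersection form of $O_1$ is zero. Rational Poincar\'e duality gives $b_2(O_1)=0$, and so $\ind(O_1)=0$ by \eqref{eq:FF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Each component $S_i$ of $S$ is a point or a circle. Let $U_i$ be disjoint tubular neighborhoods and let $U$ be their union. Lemma~\ref{lem:cut} gives $M=M_0\cup_YW$ with $W\subset U$, where $M_0$ has a collared psc metric with boundary metric $h$. Since $H_2(U)=0$, the intersection pairing of $W$ is zero.

(1) Let $B\to B\mathrm{SO}$ be the normal $1$-type of $M$ \cite{Kre}. If the universal cover of $M$ is not spin, then $B=B\mathrm{SO}\times B\pi$. Otherwise $w_2(M)$ is pulled back from a class $w\in H^2(B\pi;\Z/2)$, and $B$ is the homotopy fiber of $w_2+w\colon B\mathrm{SO}\times B\pi\to K(\Z/2,2)$. As $H^2(S_i;\Z/2)=0$, in both cases there is a map $B\mathrm{Spin}\times S_i\to B$ over $B\mathrm{SO}\times B\pi$. Through it, the $B$-structure of $U_i$ is induced by a spin structure and the projection $U_i\to S_i$.

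Apply Proposition~\ref{prop:replace} to each $W_i=W\cap U_i\to S_i$ to obtain $F_i$. The closed $B$-manifold $N=M_0\cup\bigsqcup_i(-F_i)$ has a psc metric. By \eqref{eq:cut},
\[
[M]-[N]=\sum_i[W_i\cup F_i]=0\in\Omega_4(B).
\]
Surgeries on $0$-spheres and circles make $N\to B$ a $2$-connected map. They have codimension at least three, so $N$ remains psc. By Kreck's stable classification \cite[Theorem C]{Kre}, two $B$-bordant closed $4$-manifolds with $2$-connected maps to $B$ become diffeomorphic after connected sums with copies of $S^2\times S^2$. Such connected sums preserve psc, which proves (1).

(2) We adapt the usual vanishing argument for psc metrics; see \cite{Mor} for background. Extend $h$ to any collared metric on $W$. Let $M_L$ be the result of inserting a neck $Y\times[0,L]$, with coordinate $t$ starting at $W$. Fix a spin$^c$ structure. Since $H^2(U;\R)=0$, there are closed $2$-forms $\gamma$ and $\beta$, supported in the interior of $M_0$, such that $\gamma$ represents the first Chern class of the determinant line and $[\beta]^2>0$.

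Let $\beta_L$ be the harmonic representative of $[\beta]$ on $M_L$, and put $\omega_L=\beta_L^+/\|\beta_L^+\|_{L^2}$. Then
\[
\int\beta\wedge\omega_L=\|\beta_L^+\|_{L^2}\ge\sqrt{[\beta]^2}.
\]
The integrals $\int\beta\wedge\omega_L$ and $\int\gamma\wedge\omega_L$ are bounded. Along a sequence $L\to\infty$ they converge to numbers $b>0$ and $a$, and $\omega_L$ converges smoothly on compact subsets of $W\cup(Y\times[0,\infty))$. The limit is a self-dual harmonic $L^2$-form. The space of such forms has dimension $b^+(W)=0$ \cite[Section 4]{APS}, so the limit is zero.

Choose a small $s>0$ with $2\pi a+sb\ne0$. If the Seiberg--Witten invariant were non-zero, the equations
\[
D_A\phi=0,\qquad F_A^+=q(\phi)+is\beta^+
\]
would have a solution on every $M_L$. Here $q$ is the usual quadratic map. The Weitzenb\"ock formula gives
\[
\Delta|\phi|^2\ge\tfrac12\bigl(\scal-Cs|\beta|\bigr)|\phi|^2+C^{-1}|\phi|^4
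\]
with a universal constant $C$. By the maximum principle, $|\phi|^2\le C_1$ with $C_1$ independent of $L$.

For small $s$ we also have $\Delta|\phi|^2\ge\kappa^2|\phi|^2$ on the neck and on $M_0$, with $\kappa>0$ independent of $L$. Compare $|\phi|^2$ with the function $C_1\cosh(\kappa(L-t))/\cosh(\kappa L)$, extended over $M_0$ by a constant. This gives $|\phi|^2\le2C_1e^{-\kappa t}$ on the neck and $|\phi|^2\le2C_1e^{-\kappa L}$ on $M_0$. By the Cauchy--Schwarz inequality, for each $R\le L$,
\[
\Bigl|\int q(\phi)\wedge\omega_L\Bigr|\le C_2\int_{W\cup\{t\le R\}}|\omega_L|+C_2e^{-\kappa R}.
\]
Letting first $L$ and then $R$ tend to infinity shows that the left side tends to zero. However,
\[
\int q(\phi)\wedge\omega_L=\int(F_A-is\beta)\wedge\omega_L\longrightarrow-i(2\pi a+sb)\ne0,
\]
which is a contradiction.
\end{proof}

We end with an example which any proof of the unstabilized statement would have to deal with. It is a metric version of Mazur's swindle \cite{Maz}.

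\begin{example}\label{ex:spheres}
Let $\Sigma$ be an invertible homotopy $4$-sphere, so that $\Sigma\,\#\,\Sigma'\cong S^4$ for some $\Sigma'$. Then there is a singular psc metric on $(\Sigma,\{\ast\})$.

Indeed, the connected sum decomposition embeds the complement of an open ball in $\Sigma$ as a domain $D\subset\R^4$, and we may assume that $0\in\inte D$. Removing $\inte D$ from an oriented chart of a $4$-manifold amounts to taking the connected sum with $\Sigma'$ and removing a ball. Hence $\Sigma\setminus\inte D\cong D^4$, and $D\setminus\inte(\lambda^{-1}D)\cong S^3\times[0,1]$ for large $\lambda$. Give the first piece a torpedo metric, with boundary metric $h$. The space of psc metrics on $S^3$ is path connected \cite{Mar}. So the second piece has a collared psc metric with boundary metrics $h$ and $\lambda^{-2}\Phi^*h$. Now apply Lemma~\ref{lem:selfsimilar} with $d=0$.
\end{example}

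\end{document}
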